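\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}

\title[The complete EKR theorem for perfect matchings]{The complete Erd\H{o}s-Ko-Rado theorem for $t$-intersecting families of perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of perfect matchings of $K_{2k}$ is \textsl{$t$-intersecting} if any two of its members share at least $t$ edges. We determine the largest such families for all $k\geq t\geq 1$. Each of them consists, for some $r\ge 0$, of all perfect matchings that contain at least $t+r$ out of $t+2r$ given disjoint edges, and we determine the optimal values of $r$. In particular, if $2k\geq 3t+2$, then a $t$-intersecting family has at most $(2k-2t-1)!!$ members, with equality only for the family of all perfect matchings through $t$ given edges. This proves a conjecture of Godsil and Meagher.
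\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

In this paper we solve the $t$-intersection problem for perfect matchings of the complete graph, for all values of the parameters. The model for results of this kind is the theorem of Erd\H{o}s, Ko and Rado~\cite{EKR}, which we state with the exact range obtained by Wilson~\cite{W}.

\begin{theorem}[EKR]\cite{EKR,W}
Let $n\geq (t+1)(k-t+1)$. If any two members of a family of $k$-subsets of $\{1,\dots,n\}$ have at least $t$ common elements, then the family has at most $\binom{n-t}{k-t}$ members.
\end{theorem}

The remaining values of $n$ were settled by Ahlswede and Khachatrian~\cite{AK}: the maximum is always attained by the $k$-sets that contain at least $t+r$ out of $t+2r$ given points, for a suitable $r$. Ellis, Friedgut and Pilpel~\cite{EFP} conjectured the corresponding statement for permutations of $n$ points. In 2026, Keller, Kupavskii, Lifshitz and Sheinfeld~\cite{KKLS} proved it for all $t$ once $n$ exceeds an absolute constant.

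For perfect matchings of $K_{2k}$, the case $t=1$ is due to Meagher and Moura~\cite{MM}. Godsil and Meagher~\cite{GM} gave an algebraic proof of this case, and conjectured that the perfect matchings through $t$ given edges form a largest $t$-intersecting family whenever $2k\geq 3t+2$. Lindzey~\cite{L} proved this, together with uniqueness, for each fixed $t$ and all sufficiently large $k$. Fallat, Meagher and Shirazi~\cite{FMS} proved the bound for $t=2$ and all $k\geq 3$, and Chase, Dafni, Filmus and Lindzey~\cite{CDFL} characterized the extremal families for $t=2$.

We prove that, for all $k\geq t\geq 1$, every largest $t$-intersecting family of perfect matchings has the form
\[
\F(T)=\{M : |M\cap T|\geq t+r\},
\]
where $T$ is a set of $t+2r$ disjoint edges, and we determine which $r$ occur (Theorem~\ref{thm:main}). The conjecture of Godsil and Meagher is a special case (Corollary~\ref{cor:GM}). The proof is combinatorial and needs no computer calculation.

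The work closest to ours is a 2009 preprint of Meagher~\cite{M}. It states the result for $2k\geq 3t+2$ as a theorem, and also proposes a complete version as a conjecture. Its plan is to adapt the fixing operation of Cameron and Ku~\cite{CK} to perfect matchings, and then to apply the methods of~\cite{AK}. However, the assertion that fixing preserves the size of a maximal family \cite[Theorem~2.1]{M} is false. Its proof overlooks pairs of matchings that differ in a $6$-cycle (see Example~\ref{ex:loss}), and the later papers~\cite{GM,FMS} treat the result as open. We follow the plan of~\cite{M}, and we take from it the map $M\mapsto M^e$ and the observations in Lemmas~\ref{lem:line}, \ref{lem:classes}(a) and~\ref{lem:trace}. The new ingredient is a way to recover the matchings that are lost in fixing. Roughly, a $6$-cycle causes a loss when one of its three long diagonals is fixed, but it creates room for new matchings when its sides or short diagonals are fixed. Summed over all edges of $K_{2k}$, the gains are at least the losses. For a family of maximum size, they must then balance for every single edge.

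Section~\ref{sec:background} compares the sizes of the families $\F(T)$ and collects the basic facts about fixing. Section~\ref{sec:fixing} contains the counting argument just described, which reduces the problem to one about weighted set systems. That problem is solved in Section~\ref{sec:sets}. In Section~\ref{sec:unique} we show that the reduction can be reversed, and we deduce the main theorem. We end with some open problems.

\section{Background on Perfect Matchings}\label{sec:background}

A \textsl{matching} is a set of pairwise disjoint edges of $K_{2k}$, and it is \textsl{perfect} if it has $k$ edges. There are $(2k-1)!!=(2k-1)(2k-3)\cdots 1$ perfect matchings, with the convention $(-1)!!=1$. We write $uv$ for the edge $\{u,v\}$, and use $+$ and $-$ for adding and removing elements of a set. A $t$-intersecting family is \textsl{maximal} if no perfect matching can be added to it, and \textsl{maximum} if it has the largest possible size.

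Put $d=k-t$. Distinct perfect matchings share at most $k-2$ edges, so for $d\leq 1$ a maximum family has one member. Until Theorem~\ref{thm:main} we assume that $d\geq 2$.

\subsection{Frankl families}

\begin{definition}
Let $0\leq r\leq d/2$ and let $T$ be a matching with $t+2r$ edges. The family $\F(T)$ of all perfect matchings with at least $t+r$ edges in $T$ is called a \textsl{Frankl family}, and its size is denoted by $f_r$. For $r=0$ it is called a \textsl{canonically $t$-intersecting family}.
\end{definition}

Clearly $\F(T)$ is $t$-intersecting. Let $g(s,j)$ be the number of perfect matchings of $K_{2(s+j)}$ that contain none of $j$ given disjoint edges. Then
\[
g(s,j)=\sum_{i=0}^{j}(-1)^i\binom{j}{i}(2s+2j-2i-1)!!,\qquad
f_r=\sum_{j=0}^{r}\binom{t+2r}{j}g(d-2r,j).
\]
We have the recurrence
\begin{equation}\label{eq:rec}
g(s,j+1)=2(s+j)\,g(s,j)+2j\,g(s,j-1),
\end{equation}
where the last term is absent for $j=0$. To see this, let $uv$ be the last forbidden edge. In a matching counted on the left, delete $u$ and $v$ and join their partners. The result either avoids the other $j$ forbidden edges, and then has $2(s+j)$ preimages, or contains exactly one of them, and then has two preimages. It follows that $g(s,j)>0$ except that $g(0,1)=0$, and that
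\begin{equation}\label{eq:mono}
g(s,j+1)>g(s,j)\qquad\text{unless } s=j=0.
\end{equation}

For $d\geq 3$ and $1\leq r\leq d/2$ define
\begin{equation}\label{eq:theta}
\theta_r=r\,\frac{g(d-2r,r+1)}{g(d-2r,r)}-r+1.
\end{equation}
These numbers depend only on $d$ and $r$.

\begin{lemma}\label{lem:sizes}
Let $1\leq r\leq d/2$ and $s=d-2r$.
\begin{enumerate}[label=(\alph*)]
\item The difference $f_r-f_{r-1}$ has the sign of $(t+r-1)g(s,r)-r\,g(s,r+1)$. It is negative if $d=2$, and it has the sign of $t-\theta_r$ if $d\geq 3$.
\item If $d\geq 3$, then $\theta_1=2d-2+\frac{1}{d-2}$ and $\theta_1<\theta_2<\dots<\theta_{\lfloor d/2\rfloor}$.
\item If $f_r\geq f_{r-1}$, then $d-r\geq 2$, \ $t+r-1\geq 2r(d-r)$ and $t\geq 2r+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T'\subset T$ have sizes $t+2r-2$ and $t+2r$. Counting the two differences of $\F(T)$ and $\F(T')$ gives
\[
f_r-f_{r-1}=\binom{t+2r-2}{r}g(s,r)-\binom{t+2r-2}{r-1}g(s,r+1),
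\]
and (a) follows.

Let $d\geq 3$. By~\eqref{eq:rec},
\[
\theta_r=2r(d-r)-r+1+\varepsilon_r,\qquad
\varepsilon_r=2r^2\,\frac{g(s,r-1)}{g(s,r)},\qquad 0\leq\varepsilon_r\leq\frac{r^2}{s+r-1}.
\]
For $r=1$ this gives the stated value of $\theta_1$. For $s\geq 2$ we have $\theta_{r+1}-\theta_r=2s-3+\varepsilon_{r+1}-\varepsilon_r$. If $(s,r)=(2,1)$, then $\theta_1=13/2$ and $\theta_2=7$. Otherwise $2(s+r-3)\geq r$, so~\eqref{eq:rec} gives first $g(s-2,r)\geq r\,g(s-2,r-1)$ and then $g(s-2,r+1)\leq 2(s+r-1)g(s-2,r)$. Hence $\varepsilon_{r+1}\geq (r+1)^2/(s+r-1)>\varepsilon_r$. This proves (b).

If $f_r\geq f_{r-1}$, then $d\geq 3$ and $t\geq\theta_r$. Thus $d-r\geq 2$ and $t+r-1\geq 2r(d-r)$. For $r\geq 2$ we get $t\geq 3r+1\geq 2r+3$, and for $r=1$ we get $t\geq\theta_1>4$.
\end{proof}

\subsection{Lines and covers}

If $R$ is a matching with $k-2$ edges, then the three perfect matchings that contain $R$ form the \textsl{line} on $R$.

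\begin{lemma}\label{lem:line}
If a matching $N$ shares at least $t$ edges with each of two members of the line on $R$, then $|N\cap R|\geq t$. Hence a $t$-intersecting family that contains two members of a line remains $t$-intersecting when the third is added.
\end{lemma}

\begin{proof}
Otherwise $N$ contains an edge outside $R$ from each of the two members. But edges from different perfect matchings of $K_4$ are distinct and have a common vertex.
\end{proof}

A \textsl{cover} of a family $\F$ is a matching that shares at least $t$ edges with every member of $\F$. If $\F$ is maximal, then every perfect matching that contains a cover belongs to $\F$. By Lemma~\ref{lem:line} it follows that, in a maximal family,
\begin{equation}\label{eq:covers}
|R\cap R'|\geq t\quad\text{for any two covers $R$ and $R'$ with $k-2$ edges.}
\end{equation}

\subsection{Fixing an edge}

\begin{definition}
Let $e=uv$ be an edge and $M$ a perfect matching. If $e\in M$, put $M^e=M$. Otherwise $M$ has edges $ua$ and $vb$, and we put
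\[
M^e=M-ua-vb+uv+ab.
\]
Given a family $\F$ and a perfect matching $P$ containing $e$, the \textsl{class} of $P$ is the set $\{M\in\F: M^e=P\}$. A class is \textsl{large} if it has at least three members.
\end{definition}

The edges of $M$ that are disjoint from $e$ all belong to $M^e$. A member of the class of $P$ is determined by the partner of $u$, and also by the partner of $v$.

\begin{lemma}\label{lem:classes}
Let $\F$ be a maximal $t$-intersecting family and let $e=uv$.
\begin{enumerate}[label=(\alph*)]
\item For all $M$ and $N$ we have $|M^e\cap N^e|\geq|M\cap N|$.
\item If the class of $P$ is large and $M\neq P$ belongs to it, then the $k-2$ edges of $M$ that are disjoint from $e$ form a cover. In particular $P\in\F$.
\item If the class of $P$ has exactly two members, then $P\notin\F$, and we can write $P=S+uv+ab+xy$ so that the two members are
\begin{equation}\label{eq:pair}
M_1=S+ua+vb+xy,\qquad M_2=S+ux+vy+ab.
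\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Common edges that are disjoint from $e$ are kept. If one common edge meets $e$, then $e$ takes its place. If there are two, $ua$ and $vb$, then $uv$ and $ab$ take their place.

(b) Write $M=R+ua+vb$, and suppose that $|N\cap R|<t$ for some $N\in\F$. Then $N$ contains $ua$ or $vb$, so $ab\notin N$, and $N$ has fewer than $t$ edges in $P-e=R+ab$. Hence every member of the class agrees with $N$ at $u$ or at $v$. There are at most two such members, a contradiction.

(c) For each edge $ab\in P-e$, the matching $P$ forms a line with $P-uv-ab+ua+vb$ and $P-uv-ab+ub+va$. By Lemma~\ref{lem:line} the class cannot contain exactly two members of this line. So its members differ from $P$ and come from different edges $ab$ and $xy$.
\end{proof}

So the only obstacle to fixing is the presence of classes with two members. They occur even in extremal families.

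\begin{example}\label{ex:loss}
Let $k=t+3$ with $t\geq 5$, and in the notation of~\eqref{eq:pair} let $T=S+ua+vy$. The family $\F(T)$ is maximum, by Theorem~\ref{thm:main}. It contains $M_1$ and $M_2$, but not $M_1^e=M_2^e$. Thus the operation of~\cite{M}, which replaces $M$ by $M^e$ whenever $M^e$ is not already present, makes this family smaller.
\end{example}

\section{Fixing a Maximum Family}\label{sec:fixing}

Throughout this section $\F$ is a maximum $t$-intersecting family.

\subsection{Hexagons}

A \textsl{hexagon} is a pair $H=\{M_1,M_2\}\subseteq\F$ with $|M_1\cap M_2|=k-3$, and its \textsl{core} is $S=M_1\cap M_2$. The edges of $M_1$ and $M_2$ outside $S$ form a $6$-cycle, so we may label the six vertices to have
\begin{equation}\label{eq:labels}
M_1=S+01+23+45,\qquad M_2=S+12+34+05.
\end{equation}
The fifteen edges on these vertices are the six \textsl{sides}, the six \textsl{short diagonals} and the three \textsl{long diagonals} $03$, $14$, $25$ of $H$. The pair~\eqref{eq:pair} is a hexagon that has $e$ as a long diagonal.

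A \textsl{witness} for $H$ is a member $N\in\F$ with $|N\cap S|<t$. A witness must contain a side from $M_1$ and a side from $M_2$. Since these are disjoint, they form one of the three pairs of opposite sides
\[
\{01,34\},\qquad\{12,45\},\qquad\{23,05\}.
\]
We call this pair the \textsl{type} of $N$. As $N$ contains no further side, $|N\cap S|=t-1$. The witness is \textsl{closed} if it also contains the long diagonal that joins the two remaining vertices, and \textsl{open} otherwise. By maximality, the matching
\[
M_3=S+03+14+25
\]
belongs to $\F$ if and only if every witness is closed.

\begin{definition}
A hexagon is \textsl{rigid} if it has witnesses of at least two types. If $\{M_1,M_2\}$ is rigid and $M_3\in\F$, then $\{M_1,M_2,M_3\}$ is called a \textsl{triad}.
\end{definition}

If $H$ is rigid, then $M_1$, $M_2$ and possibly $M_3$ are the only members of $\F$ that contain $S$. Indeed, suppose that the first two types occur. Then such a member contains one of $01,34,25$ and one of $12,45,03$, and the only disjoint choices are $\{01,45\}$, $\{34,12\}$ and $\{25,03\}$.

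The nine edges of a triad outside $S$ form a $K_{3,3}$, and each witness contains one of the three other perfect matchings of this $K_{3,3}$. So all three pairs in a triad are rigid hexagons. Each of the nine edges is a long diagonal of one of these hexagons and a side of the other two.

\subsection{Hexagons that are not rigid}

Let $e=uv$. We first make up for the classes with two members that are not rigid.

\begin{definition}
A \textsl{hinge} at $e$ is a triple $(S,a,y)$, where $S$ is a matching with $k-3$ edges that misses the four distinct vertices $u,v,a,y$, such that $S+ua$ and $S+vy$ are covers but $S$ is not. If $b$ and $x$ are the other two vertices missed by $S$, then the \textsl{hinge matchings} of $(S,a,y)$ are
\[
S+ay+ub+vx\qquad\text{and}\qquad S+ay+ux+vb.
\]
\end{definition}

For a hinge there is some $N\in\F$ with $|N\cap S|<t$. Every such $N$ has $|N\cap S|=t-1$ and contains $ua$ and $vy$.

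Let $n_e$ be the number of classes with exactly two members, $p_e$ the number of hinges at $e$, and $h_e$ the number of rigid hexagons that have $e$ as a long diagonal. Suppose that the class~\eqref{eq:pair} is not rigid. Since $P\notin\F$, it has a witness whose type is not $\{ab,xy\}$. After possibly exchanging the names of $M_1$ and $M_2$, all its witnesses therefore have type $\{ua,vy\}$, and $(S,a,y)$ is a hinge. A hinge determines the pair~\eqref{eq:pair} up to the choice of the names $b$ and $x$. Hence
\begin{equation}\label{eq:twoclasses}
n_e\leq 2p_e+h_e.
\end{equation}

Let $\G_e$ consist of the matchings $M^e$ for $M\in\F$, the members of the large classes, and all hinge matchings at $e$.

\begin{lemma}\label{lem:Ge}
The family $\G_e$ is $t$-intersecting, and $|\G_e|=|\F|-n_e+2p_e$.
\end{lemma}

\begin{proof}
The matchings $M^e$ and the members of the large classes together form a $t$-intersecting family of size $|\F|-n_e$, by Lemma~\ref{lem:classes}.

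Let $(S,a,y)$ be a hinge and let $N\in\F$. Either $|N\cap S|\geq t$, or $|N\cap S|=t-1$ and $ay\in N^e$. In both cases $N^e$ has at least $t$ edges in $S+ay$. A member of a large class that does not contain $e$ contains a cover $R$ with $k-2$ edges that misses $u$ and $v$, and~\eqref{eq:covers} gives $|R\cap S|=|R\cap(S+ua)|\geq t$. If $(S',a',y')$ is a hinge, then likewise $|S\cap S'|=|(S+ua)\cap(S'+vy')|\geq t$. So $\G_e$ is $t$-intersecting.

It remains to show that the hinge matchings are new and distinct. Choose $N\in\F$ with $|N\cap S|<t$. As $N$ contains $ua$ and $vy$, it shares only $t-1$ edges with either hinge matching of $(S,a,y)$. So these are not in $\F$, and they do not contain $e$. If one of them is also a hinge matching of $(S',a',y')$, then $S'+a'y'=S+ay$. Since $ay\notin N$, we get $|N\cap S'|<t$, so $N$ contains $ua'$ and $vy'$. Thus $(S',a',y')=(S,a,y)$.
\end{proof}

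Let $\Z_e$ be the set of perfect matchings that contain $e$, have an empty class, and lie on a line whose other two members are of the form $M^e$ with $M\in\F$. Define
\[
\F^e=\G_e\cup\Z_e.
\]
This union is disjoint, and it is $t$-intersecting by Lemma~\ref{lem:line}. Since $\F$ is maximum, Lemma~\ref{lem:Ge} and~\eqref{eq:twoclasses} give
\begin{equation}\label{eq:upper}
|\Z_e|\leq n_e-2p_e\leq h_e\qquad\text{for every edge } e.
\end{equation}

\subsection{Rigid hexagons}

We now prove the reverse of~\eqref{eq:upper} on average. Let $H=\{M_1,M_2\}$ be a rigid hexagon with core $S$, and let $e$ be a side or a short diagonal of $H$. Then $M_1^e$ and $M_2^e$ are two different members of the line on $S+e$. We denote the third member by $Q(H,e)$. With the labels~\eqref{eq:labels},
\[
Q(H,01)=S+01+24+35,\qquad Q(H,02)=S+02+14+35.
\]
We say that $e$ is \textsl{productive} for $H$ if the class of $Q(H,e)$ is empty, that is, if $Q(H,e)\in\Z_e$.

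\begin{lemma}\label{lem:productive}
If a rigid hexagon lies in a triad, then its six sides are productive. Every other rigid hexagon has at least eight productive edges.
\end{lemma}

\begin{proof}
Suppose that $X$ is in the class of $Q=Q(H,e)$. Every edge of $X$ belongs to $Q$ or meets $e$, and $X$ shares an edge outside $S$ with every witness. We show that this is impossible in the following three cases.

\smallskip\noindent{\bf Case 1.} \emph{The edge $e$ is a side, and some witness contains it.}
Say $e=01$. This witness has type $\{01,34\}$ and contains neither $24$ nor $35$. So $01\in X$, and $X=Q$. But a witness of another type contains none of $01,24,35$.

\smallskip\noindent{\bf Case 2.} \emph{The edge $e$ is a side, no witness contains it, and some witness is closed.}
Say $e=01$. Both other types occur, and by a reflection we may assume that the closed witness contains $12,45,03$. Then $X$ contains $12$ or $03$, so
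\[
X=S+04+12+35\qquad\text{or}\qquad X=S+03+15+24.
\]
A witness of type $\{23,05\}$ contains none of these six edges.

\smallskip\noindent{\bf Case 3.} \emph{The edge $e$ is a short diagonal, and some open witness has a type that covers both ends of $e$.}
Say $e=02$, so that the type is $\{23,05\}$. This witness contains neither $14$ nor $35$. So $X$ contains $05$ or $23$, and either way $X=S+05+23+14$. A witness of another type contains none of $05,23,14$.

\smallskip
By Case~1 at least four sides are productive, and by Case~2 all six are if some witness is closed. By Case~3 each type that has an open witness gives two productive short diagonals, and different types give different diagonals. So there are at least $6+2$ productive edges if both open and closed witnesses occur, and at least $4+4$ if all witnesses are open. If all witnesses are closed, then $H$ lies in a triad.
\end{proof}

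\begin{lemma}\label{lem:two}
For each $Q\in\Z_e$ there are at most two rigid hexagons $H$ with $Q(H,e)=Q$.
\end{lemma}

\begin{proof}
Suppose that $Q=Q(H,e)$ and that $N$ is a witness for $H$. We may label $H$ so that $e$ is $01$ or $02$. Table~\ref{tab:paths} describes the graph $Q\cup N$ near $e$.

\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\toprule
type of $N$ & $Q=S+01+24+35$, \ $e=01$ & $Q=S+02+14+35$, \ $e=02$\\
\midrule
$\{01,34\}$ & common edge $01$ & path $2,0,1,4,3,5$\\
$\{12,45\}$ & path $0,1,2,4,5,3$ & path $0,2,1,4,5,3$\\
$\{23,05\}$ & path $1,0,5,3,2,4$ & $4$-cycle $0,2,3,5$\\
\bottomrule
\end{tabular}
\medskip
\caption{The union of $Q(H,e)$ with a witness}
\label{tab:paths}
\end{table}

For one type, the component of $e$ in $Q\cup N$ has at most four vertices. For the other two types, the six vertices of $H$ form a path in $Q\cup N$ whose first edge is $e$, and $|N\cap Q|=|N\cap S|=t-1$. Since $H$ is rigid, we can choose a witness $N$ of one of these two types. Then the component of $e$ is a cycle of length at least six.

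Let $H'$ be any rigid hexagon with $Q(H',e)=Q$. Its core is contained in $Q$, so the same $N$ is a witness for $H'$. By the table applied to $H'$, the six vertices of $H'$ form a path in $Q\cup N$ whose first edge is $e$. There are just two such paths, one in each direction along the cycle. So there are at most two possibilities for the core of $H'$.

This finishes the proof, unless one of these cores is the core of a triad. In that case $N$ is a closed witness for the triad, so the cycle has length six and the two paths have the same vertices. Hence every $H'$ lies in this one triad. The edge $e$ is not a short diagonal of $H'$, since then $Q=M^e$ for the third member $M$ of the triad, whereas the class of $Q$ is empty. So $e$ is a side of $H'$, and only two hexagons of the triad have $e$ as a side.
\end{proof}

\begin{theorem}\label{thm:fix}
Let $\F$ be a maximum $t$-intersecting family. Then every rigid hexagon lies in a triad. For every edge $e=uv$ the family $\F^e$ is again maximum, and it is obtained from $\F$ by making the following replacements.
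\begin{enumerate}[label=(R\arabic*)]
\item A matching $M$ with $e\notin M$ that is alone in its class is replaced by $M^e$.
\item For each hinge $(S,a,y)$ at $e$, the four matchings
\[
\begin{array}{ll}
S+ua+vb+xy,\quad & S+ux+vy+ab,\\
S+ua+vx+by, & S+ub+vy+ax
\end{array}
\]
are replaced by $S+uv+ab+xy$, \ $S+uv+ax+by$ and the two hinge matchings.
\item For each triad
\begin{equation}\label{eq:triad}
S+ua+vb+xy,\qquad S+ux+vy+ab,\qquad S+uv+ay+bx,
\end{equation}
the first two members are replaced by $S+uv+ab+xy$ and $S+uv+ax+by$.
\end{enumerate}
The set $\Z_e$ consists of the matchings $S+uv+ax+by$ in \textup{(R3)}.
\end{theorem}

\begin{proof}
Let $h$ be the number of rigid hexagons, and let $\pi$ be the number of pairs $(H,e)$ in which $H$ is rigid and $e$ is productive for $H$. Each hexagon has three long diagonals. So Lemma~\ref{lem:productive}, Lemma~\ref{lem:two} and~\eqref{eq:upper} give
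\[
6h\leq\pi\leq 2\sum_e|\Z_e|\leq 2\sum_e h_e=6h.
\]
Equality holds throughout. From the first equality, every rigid hexagon lies in a triad and only its sides are productive. From the second, every member of $\Z_e$ is $Q(H,e)$ for some rigid hexagon $H$, which has $e$ as a side. It is therefore the matching $S+uv+ax+by$ for some triad~\eqref{eq:triad}. From the third, equality holds in~\eqref{eq:upper} for every $e$, so $|\F^e|=|\F|$.

There are $h_e=|\Z_e|$ triads of the form~\eqref{eq:triad}, so they correspond bijectively to the members of $\Z_e$. Finally, equality in~\eqref{eq:twoclasses} means that the matchings removed in (R2) and (R3) are exactly the members of the classes of size two, each listed once.
\end{proof}

\subsection{Fixed families}

Let $B$ be a perfect matching. A family $\F$ is \textsl{fixed on $B$} if $M^e\in\F$ for all $M\in\F$ and $e\in B$.

\begin{corollary}\label{cor:fixed}
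Every maximum family can be turned into a maximum family that is fixed on $B$ by finitely many steps $\F\mapsto\F^e$.
\end{corollary}

\begin{proof}
Let $e\in B$. In each of (R1)--(R3), an edge disjoint from $e$ occurs in at least as many new matchings as old ones. The edge $e$ occurs in a new matching and in no old one, and no other edge of $B$ meets $e$. So $\sum_{M\in\F}|M\cap B|$ strictly increases unless $\F^e=\F$. When $\F^e=\F$ for all $e\in B$, the family is fixed on $B$.
\end{proof}

\begin{lemma}\label{lem:trace}
If $\F$ is $t$-intersecting and fixed on $B$, then $|M\cap N\cap B|\geq t$ for all $M,N\in\F$.
\end{lemma}

\begin{proof}
Suppose that $M$ and $N$ share an edge $ua\notin B$, and let $e$ be the edge of $B$ at $u$. The two new edges of $M^e$ meet $ua$, so they are not in $N$. Hence $M^e\in\F$ and $M^e\cap N\subsetneq M\cap N$. Repeating this, we reach some $M'\in\F$ with $M'\cap N\subseteq M\cap N\cap B$.
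\end{proof}

\section{Weighted Set Systems}\label{sec:sets}

Identify the edges of $B$ with $[k]=\{1,\dots,k\}$. Give $A\subseteq[k]$ the \textsl{weight} $w(A)=g(0,k-|A|)$, which is the number of perfect matchings $M$ with $M\cap B=A$. The weight is positive unless $|A|=k-1$. The weight of a set system is the sum of the weights of its members. Put
\[
\A_r=\{A\subseteq[k]: |A\cap[t+2r]|\geq t+r\}.
\]

The next proof uses the generating set method~\cite{AK} and the pushing--pulling method~\cite{AK2} of Ahlswede and Khachatrian, arranged as in Filmus~\cite{Fi}. Generating sets were applied with such weights in~\cite{M}, and to permutations in~\cite{MP}. Since our weights do not come from a product measure, we give all details.

Recall that for $i<j$ the \textsl{shift} $\sigma_{ij}$ replaces a member $A$ with $j\in A$ and $i\notin A$ by $A-j+i$, unless that set is already a member. Shifts preserve the $t$-intersecting property and the number of sets of each size. Finitely many shifts produce a \textsl{left-compressed} system, that is, one that no shift changes~\cite{EKR,Fr}.

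\begin{theorem}\label{thm:sets}
Let $\A$ be a $t$-intersecting system of subsets of $[k]$ that has maximum weight and is maximal under inclusion. Then $\A$ is obtained from some $\A_r$ by permuting $[k]$.
\end{theorem}

\begin{proof}
If $\A$ contains a $t$-set, then it is a copy of $\A_0$. So assume that it does not. By maximality it then contains all sets of size at least $k-1$. These two properties and the weight are preserved by shifts. The shifted systems are again maximal, since every missing set has positive weight, and so they are closed under taking supersets. In Steps~1 and~2 we assume that $\A$ is left-compressed, and in Step~3 we undo the shifts.

\smallskip\noindent{\bf Step 1.}
Let $m$ be the least integer such that membership in $\A$ depends only on the intersection with $[m]$, and put $s=k-m$. In this step we regard $\A$ as a system of subsets of $[m]$, in which an $a$-set has weight $g(s,m-a)$. Let
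\[
\D_a=\{A\in\A: |A|=a,\ m\in A,\ A-m\notin\A\}.
\]
Choose $a$ with $\D_a\neq\emptyset$, and put $b=m+t-a$. Since $[k-1]$ is in the original system, we do not have $a=m=k$. So $g(s,m-a+1)>g(s,m-a)$ by~\eqref{eq:mono}.

Suppose that $A\in\D_a$ and $C\in\A$ satisfy $|(A-m)\cap C|<t$. Then $m\in C$ and $|A\cap C|=t$, so $C-m\notin\A$. Also $A\cup C=[m]$, as otherwise $C-m+i\in\A$ for some $i\notin A\cup C$, and this set meets $A$ in only $t-1$ elements. Hence $C\in\D_b$.

If $a\neq b$, we may therefore delete $\D_b$ and add the sets $A-m$ for $A\in\D_a$, and the system stays $t$-intersecting. (For two added sets, note that $(A-m)\cap(A'-m)=(A-m)\cap A'$.) Thus
\[
|\D_a|\,g(s,m-a+1)\leq|\D_b|\,g(s,m-b).
\]
In particular $\D_b\neq\emptyset$, so the same holds with $a$ and $b$ exchanged. The sum of these two inequalities contradicts~\eqref{eq:mono}.

Hence $a=b$, so $m=t+2r$ and $a=t+r$ for some $r\geq 1$. Some $i\in[m-1]$ is missing from at least a fraction $r/(m-1)$ of the members of $\D_a$. Delete the members of $\D_a$ that contain $i$, and add $A-m$ for the others. Two sets that miss $i$ do not have union $[m]$, so the system stays $t$-intersecting. This gives $r\,g(s,r+1)\leq(t+r-1)g(s,r)$. By Lemma~\ref{lem:sizes},
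\begin{equation}\label{eq:tlarge}
t\geq 2\qquad\text{and}\qquad\frac{t+r-1}{r}\geq 2(d-r)\geq d.
\end{equation}

\smallskip\noindent{\bf Step 2.}
We return to subsets of $[k]$. Let $\ell$ be the largest integer such that $\A$ is invariant under the permutations of $[\ell]$. If $\ell\geq m$, then $\A=\A_r$, because $\D_{t+r}\neq\emptyset$. Suppose that $\ell<m$.

For $1\leq a\leq\ell$, let $\cP_a$ consist of the sets $A\in\A$ with $|A\cap[\ell]|=a$ and $\ell+1\notin A$, for which $A-i+(\ell+1)\notin\A$ for some (equivalently, every) $i\in A\cap[\ell]$. There is a system $\X_a$ of subsets of $\{\ell+2,\dots,k\}$ such that $\cP_a$ consists of all sets $Y\cup X$ with $Y\in\binom{[\ell]}{a}$ and $X\in\X_a$. Let $\cP'_a$ consist of all sets $Y\cup\{\ell+1\}\cup X$ with $Y\in\binom{[\ell]}{a-1}$ and $X\in\X_a$. These are not in $\A$, so they have positive weight. For each $X$, their total weight is $a/(\ell-a+1)$ times that of the corresponding members of $\cP_a$. Since $\A$ is left-compressed and $\ell$ is largest, we can choose $a$ with $\cP_a\neq\emptyset$. Put $b=\ell+t-a$.

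We claim that if $A'\in\cP'_a$ and $C\in\A$ satisfy $|A'\cap C|<t$, then $C\in\cP_b$ and $A'\cap C\subseteq[\ell]$. For every $i\in[\ell]\setminus A'$, the set $A=A'-(\ell+1)+i$ is in $\A$. This forces $i\in C$, \ $\ell+1\notin C$, \ $|A\cap C|=t$ and $|A'\cap C|=t-1$. In particular $[\ell]\subseteq A'\cup C$. If some $j>\ell+1$ were in $A'\cap C$, then $C-j+(\ell+1)\in\A$ would meet $A$ in only $t-1$ elements. So $A'\cap C\subseteq[\ell]$, which gives $|C\cap[\ell]|=b$. Finally $C-i+(\ell+1)$ meets $A$ in only $t-1$ elements, so it is not in $\A$. This proves the claim.

If $A',A''\in\cP'_a$ and $|A'\cap A''|<t$, then the claim applies to $C=A''-(\ell+1)+i\in\cP_a$, where $i\in[\ell]\setminus A''$. It shows that $a=b$, and that $A'$ and $A''$ have no common element greater than $\ell+1$.

Suppose that $a\neq b$. Then we may delete $\cP_b$ and add $\cP'_a$, so
\[
\frac{a}{\ell-a+1}\,w(\cP_a)\leq w(\cP_b).
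\]
Hence $\cP_b\neq\emptyset$, and the same holds with $a$ and $b$ exchanged. Multiplying, we get $ab\leq(\ell-a+1)(\ell-b+1)=(b-t+1)(a-t+1)$, which is false as $t\geq 2$.

So $a=b$, that is, $\ell=t+2\rho$ and $a=t+\rho$ with $0\leq\rho<r$. If $\emptyset\in\X_a$, then $\A$ contains all $(t+\rho)$-subsets of $[\ell]$. This forces $\A=\A_\rho$, contrary to $\ell<m$. So the members of $\X_a$ are non-empty, and for some $j>\ell+1$ the members of $\cP_a$ that contain $j$ carry at least a fraction $1/(k-\ell-1)$ of $w(\cP_a)$. Delete the members of $\cP_a$ that miss $j$, and add the members of $\cP'_a$ that contain $j$. The system stays $t$-intersecting, so
\[
\frac{t+r-1}{r}\leq\frac{t+\rho}{\rho+1}=\frac{a}{\ell-a+1}\leq k-\ell-2<d.
\]
This contradicts~\eqref{eq:tlarge}. Hence $\A=\A_r$.

\smallskip\noindent{\bf Step 3.}
Suppose that $\mathcal{B}$ is $t$-intersecting and that $\sigma_{ij}(\mathcal{B})=\{A:|A\cap T|\geq t+r\}$, where $|T|=t+2r$, \ $r\geq 1$ and $t\geq 2$. It suffices to show that $\mathcal{B}$ has the same form. If $T$ contains both or neither of $i$ and $j$, then $\sigma_{ij}(\mathcal{B})$ is symmetric in $i$ and $j$, so no set was moved. The case $j\in T$, $i\notin T$ cannot occur, because $\sigma_{ij}$ is idempotent.

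Let $i\in T$ and $j\notin T$. Then $\mathcal{B}$ is determined by a choice of exactly one of $Y+i$ and $Y+j$, for each set $Y$ that avoids $i$ and $j$ and has $|Y\cap T|=t+r-1$. Two such sets with $t-1$ common elements make the same choice. On the sets $Y\subseteq T-i$, this relation is the Kneser graph of the $r$-subsets of a $(t+2r-1)$-set, which is connected since $t\geq 2$. Every other $Y$ has $t-1$ elements in common with one of these. So all the choices agree, and $\mathcal{B}$ is defined by $T$ or by $T-i+j$.
\end{proof}

\begin{corollary}\label{cor:fixedFrankl}
A maximum family $\F$ that is fixed on $B$ is a Frankl family.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:trace}, the sets $M\cap B$ with $M\in\F$ form a $t$-intersecting system. Extend it to a maximal one, $\A$. For any $t$-intersecting system $\mathcal{B}$, the family $\{M:M\cap B\in\mathcal{B}\}$ is $t$-intersecting and has size $w(\mathcal{B})$. Hence $\F=\{M:M\cap B\in\A\}$ and $\A$ has maximum weight. Now apply Theorem~\ref{thm:sets}.
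\end{proof}

\section{Characterization of the Maximum Families}\label{sec:unique}

Corollaries~\ref{cor:fixed} and~\ref{cor:fixedFrankl} show that the maximum size is $\max_r f_r$. To find all maximum families, we prove that $\F$ is a Frankl family whenever $\F^e$ is one. As in \cite[Theorem~2.5]{M}, the idea is to use pairs with exactly $t$ common edges.

Until Theorem~\ref{thm:main}, let $\F$ be a maximum family, let $e=uv$, and suppose that $\F^e=\F(T)$ with $|T|=t+2r$. Put $s=d-2r$. By Lemma~\ref{lem:sizes}(c), we have $s+r=d-r\geq 2$, and $t\geq 2r+3$ if $r\geq 1$.

\subsection{Edges outside $T$}

\begin{lemma}\label{lem:outside}
If $e\notin T$, then $\F=\F(T)$.
\end{lemma}

\begin{proof}
The family $\F^e$ is closed under $M\mapsto M^e$. This is clear except for the hinge matchings, which have the same image as $S+ua+vy+bx\in\F$. Suppose that $e$ meets an edge $f\in T$. Since $g(s,r)>0$, some $M$ has exactly $t+r$ edges in $T$, including $f$. Then $M^e\notin\F(T)$, a contradiction. So $e$ is disjoint from all edges of $T$.

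Suppose that a replacement (R2) or (R3) is made. Then $\F(T)$ contains the line on $S+e$. Some member of this line has no edge of $T$ outside $S$, so $|S\cap T|\geq t+r$, and $S$ is a cover of $\F(T)$. But some $N\in\F$ has $|N\cap S|=t-1$ and contains $\{ua,vy\}$ or $\{ux,vb\}$. Then $N^e\in\F(T)$ and $|N^e\cap S|=t-1$, a contradiction.

Hence every member of $\F(T)$ that does not contain $e$ lies in a large class of $\F$. Let $P\in\F(T)$ contain $e$. As $d-r\geq 2$, there is an edge $ab\in P-e$ such that $P-ab$ still has at least $t+r$ edges in $T$. Then $P-uv-ab+ua+vb$ is in $\F(T)$, so the class of $P$ is large. Thus no replacement (R1) is made either.
\end{proof}

\subsection{Edges in $T$}

Now let $e\in T$ and put $U=T-e$. For $X\in\F$ the matching $X^e$ misses at most $r$ edges of $U$, so $X$ misses at most $r+1$ of them.

Call two members of $\F(T)$ \textsl{tight} if they both contain $e$ and have exactly $t$ common edges. This happens if and only if both contain $e$, each misses exactly $r$ edges of $U$, no edge of $U$ is missed by both, and they share no edge outside $T$. For $M,N\in\F$ we write $M\sim N$ if $M^e$ and $N^e$ are tight. In that case the edges of $M\cap N$ that are disjoint from $e$ lie among the $t-1$ edges of $U\cap M^e\cap N^e$. So if $M\sim N$, then the following hold.
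\begin{enumerate}[label=(T\arabic*)]
\item $M$ and $N$ agree at $u$ or at $v$.
\item If $ua,vb\in M$ and $ab\in U\cap N^e$, then $ua,vb\in N$.
\item If $M$ and $N$ both contain $ua$ and $vb$, where $ua\neq e$, then $ab\in U$.
\end{enumerate}

\begin{lemma}\label{lem:common}
There are $M,N\in\F$ with $M\sim N$. For any such pair, any $X\in\F$ and any set $J\subseteq U$ with $|J|\leq 1$, there is $Y\in\F$ such that
\begin{enumerate}[label=(\alph*)]
\item $Y\sim M$ and $Y\sim N$;
\item $J\subseteq Y^e$ and $U\setminus Y^e\subseteq X$;
\item $X^e\cap Y^e\subseteq T$, or else $r=0$ and $Y=X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the set of the $2s$ vertices missed by $T$, and write $V(I)$ for the set of vertices of a matching $I$.

\smallskip\noindent{\bf Step 1.} \emph{A pair $M\sim N$ exists.}
Take disjoint $r$-subsets $I$ and $I'$ of $U$. Extend $T\setminus I$ to a perfect matching $P$ that avoids $I$. Then extend $T\setminus I'$ to a perfect matching $P'$ whose new edges are not in $P$. Both are possible as $s+r\geq 2$, and $P$ and $P'$ are tight. If $\Z_e=\emptyset$, then their classes are non-empty and we are done.

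If $\Z_e\neq\emptyset$, then there is a triad~\eqref{eq:triad}. Each of its witnesses contains one of
\begin{equation}\label{eq:three}
\{uv,ab,xy\},\qquad\{ua,vy,bx\},\qquad\{ux,vb,ay\},
\end{equation}
and some witness $N_0$ contains the second or the third. Then
\begin{equation}\label{eq:N0}
uv,\,ay,\,bx\in N_0^e\qquad\text{and}\qquad|N_0^e\cap S|=t-1.
\end{equation}
So $N_0\sim S+ua+vb+xy$.

\smallskip\noindent{\bf Step 2.} \emph{A candidate $Q$ for $Y^e$.}
Let $M\sim N$, $X$ and $J$ be given. Choose $I\subseteq(U\cap M^e\cap N^e\cap X)\setminus J$ with $|I|=r$. For $r\geq 1$ this is possible, because at most $3r+2$ edges of $U$ are excluded and $|U|=t+2r-1\geq 4r+2$. We look for a perfect matching $L$ on $V(I)\cup W$ that has no edge in $M^e$, $N^e$ or $X^e$. The forbidden edges are those of $I$ and those of three matchings inside $W$.
\begin{itemize}
\item If $s+r\geq 4$, then the allowed edges form a graph on $2(s+r)$ vertices with minimum degree at least $2(s+r)-4\geq s+r$. It has a Hamilton cycle by Dirac's theorem, and so it has a perfect matching.
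\item If $s\leq r$, take a perfect matching on $V(I)$ that avoids $I$, delete $s$ of its edges and match their ends to $W$. (If $r=s=1$, just match $V(I)$ to $W$.)
\item If $(s,r)=(2,1)$, then $M^e$ and $N^e$ each have one edge inside $W$, and $X^e$ has at most two. Take one of the remaining edges inside $W$, and match the other two vertices of $W$ to $V(I)$.
\item If $(s,r)=(2,0)$, let $L$ be the perfect matching on $W$ used by neither $M^e$ nor $N^e$. Then $X^e$ contains $L$ or avoids it.
\item If $(s,r)=(3,0)$, then the edges inside $W$ that are not in $M^e\cup N^e$ form a triangular prism, which splits into three perfect matchings. If $X^e$ avoids one of them, take that one as $L$. Otherwise all three edges of $X^e$ inside $W$ lie in the prism, and we take these as $L$.
\end{itemize}
These cases are exhaustive. The matching $Q=(T\setminus I)\cup L$ is tight with $M^e$ and $N^e$, contains $J$, and has $U\setminus Q=I\subseteq X$. Either $r=0$ and $Q=X^e$, in which case we take $Y=X$, or $X^e\cap Q\subseteq T$. In the latter case any member of the class of $Q$ can serve as $Y$.

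\smallskip\noindent{\bf Step 3.} \emph{The class of $Q$ is empty.}
Then $Q\in\Z_e$, so $Q=S+uv+ax+by$ for a triad~\eqref{eq:triad}. As $Q$ is tight with $M^e$ and $N^e$, both $M$ and $N$ are witnesses for this triad. By (T1) they contain the same set from~\eqref{eq:three}. So $M^e\cap N^e$, which is a subset of $T$, contains $\{ab,xy\}$ or $\{ay,bx\}$.

Take $N_0$ as in~\eqref{eq:N0}. The matchings $N_0^e$ and $Q$ are tight and both miss $ab$, so $ab\notin T$. Hence $ay,bx\in T$, and since $Q$ misses them they are in $I$. So $T$, $M^e$, $N^e$ and $X^e$ all contain $ay$ and $bx$. Therefore each of these four matchings has the same intersection with $S+uv+ab+xy$ as with $Q$, and we can take $Y=S+ua+vb+xy$.
\end{proof}

\begin{lemma}\label{lem:inside}
If $e\in T$, then $\F$ is a Frankl family.
\end{lemma}

\begin{proof}
Since $|\F|=f_r$, it suffices to find a matching $T'$ with $t+2r$ edges such that $|X\cap T'|\geq t+r$ for all $X\in\F$.

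\smallskip\noindent{\bf Case 1.} \emph{There is a pair $M\sim N$ such that $ua,vb\in M$ for some edge $ab\in U$.}
Put $T'=U-ab+ua+vb$. Given $X\in\F$, take $Y$ from Lemma~\ref{lem:common} with $J=\{ab\}$, and put $I=U\setminus Y^e$. By (T2) we have $Y=Y^e-uv-ab+ua+vb$. If $r=0$ and $Y=X$, then $X\supseteq T'$. Otherwise (c) gives $X\cap Y\subseteq T'\setminus I$. Since $I\subseteq X\cap T'$, we get $|X\cap T'|\geq t+r$.

\smallskip\noindent{\bf Case 2.} \emph{There is no such pair.}
Fix $M\sim N$. By (T1) and the symmetry between $u$ and $v$, we may assume that $M$ and $N$ contain the same edge $e'$ at $u$. We use the following fact: if $M'\sim N'$ both contain $e'$, then so does every $Y$ with $Y\sim M'$ and $Y\sim N'$. For $e'=e$ this is immediate from (T1). For $e'\neq e$, (T3) shows that $M'$ and $N'$ differ at $v$. So $Y$ cannot agree with both of them at $v$, and (T1) applies again.

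The edge $e'$ is disjoint from the edges of $U$. For suppose that $e'=ua$ and $ab\in U$, and take $Y$ from Lemma~\ref{lem:common} with $J=\{ab\}$. Then $ua\in Y$ and $ab\in Y^e$, so $vb\in Y$, which puts us in Case~1. Thus $T'=U+e'$ is a matching.

Given $X\in\F$, take $Y$ from Lemma~\ref{lem:common} for the pair $M\sim N$, so that $e'\in Y$. If $e'\neq e$ and $X$ agrees with $Y$ at $v$, apply the lemma again, to the pair $M\sim Y$. The new matching also contains $e'$, so by (T3) it differs from $Y$ at $v$, and we use it in place of $Y$. We may thus assume that $e'$ is the only edge meeting $e$ that $X$ and $Y$ can share. In particular, if $Y=X$ with $r=0$, then $e'=e$ and $X\supseteq T'$. Otherwise (c) gives $X\cap Y\subseteq T'\setminus I$, where $I=U\setminus Y^e\subseteq X$, and again $|X\cap T'|\geq t+r$.
\end{proof}

\subsection{The main theorem}

Recall the numbers $\theta_r$ from~\eqref{eq:theta}, and put $\theta_0=0$ and $\theta_{\lfloor d/2\rfloor+1}=\infty$.

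\begin{theorem}\label{thm:main}
Let $k\geq t\geq 1$ and $d=k-t$. The largest size of a $t$-intersecting family of perfect matchings of $K_{2k}$ is
\[
\max_{0\leq r\leq d/2}\ \sum_{j=0}^{r}\binom{t+2r}{j}g(d-2r,j),
\]
and every family of this size is a Frankl family $\F(T)$. If $d\leq 2$, then $\F(T)$ is maximum exactly when $|T|=t$. If $d\geq 3$ and $|T|=t+2r$, then $\F(T)$ is maximum exactly when $\theta_r\leq t\leq\theta_{r+1}$.
\end{theorem}

\begin{proof}
The case $d\leq 1$ is trivial, so let $d\geq 2$ and let $\F$ be maximum. By Corollaries~\ref{cor:fixed} and~\ref{cor:fixedFrankl}, finitely many steps $\F\mapsto\F^e$ lead from $\F$, through maximum families, to a Frankl family. Applying Lemmas~\ref{lem:outside} and~\ref{lem:inside} to these steps in reverse order shows that $\F$ is a Frankl family. The optimal values of $r$ are given by Lemma~\ref{lem:sizes}(a) and~(b).
\end{proof}

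For $d\geq 3$ we have $\theta_1=2d-2+1/(d-2)$, and $t\leq 2d-2$ is equivalent to $2k\geq 3t+2$. This gives the conjecture of Godsil and Meagher, along with the exact range in which its bound holds.

\begin{corollary}\label{cor:GM}
If $2k\geq 3t+2$ or $k\leq t+2$, then a $t$-intersecting family of perfect matchings of $K_{2k}$ has at most $(2k-2t-1)!!$ members, and only the canonically $t$-intersecting families attain this bound. For $(k,t)=(8,5)$ the bound holds, and it is also attained by the Frankl families with $r=1$. For all other $k\geq t\geq 1$ the bound fails.
\end{corollary}

\begin{example}
For $k=t+4$ we have $f_0=105$, $f_1=12t+27$ and $f_2=(t+4)(t+3)+1$, with $\theta_1=13/2$ and $\theta_2=7$. So the maximum families have $r=0$ for $t\leq 6$ and $r=2$ for $t\geq 8$. For $t=7$ both $r=1$ and $r=2$ are optimal, with $111$ members.
\end{example}

\section{Further Work}

The conjecture of Ellis, Friedgut and Pilpel concerns perfect matchings of $K_{n,n}$, and the result of~\cite{KKLS} leaves finitely many values of $n$ open. Our argument does not apply there as it stands. The gains in Lemma~\ref{lem:productive} are third members of lines, and in a bipartite graph a line has only two members. Is there another way to make up for the rigid hexagons in that setting?

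The proof of Theorem~\ref{thm:fix} uses that the family is maximum, and so it gives no stability statement. It would be interesting to find, for all $k$ and $t$, the largest $t$-intersecting families that are not contained in a Frankl family.

Finally, the proofs in~\cite{GM,L,FMS} use the ratio bound in the perfect matching association scheme. For which $k$ and $t$ is there a weighted adjacency matrix whose ratio bound equals the maximum in Theorem~\ref{thm:main}?

\end{document}
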